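\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1:}}

\begin{document}

\title{Eigenfunction and Bochner Riesz estimates for rough and for random boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our aim is to find out how $L^\infty$ estimates for Dirichlet eigenfunctions depend on the boundary. We shall obtain the sharp exponents, and the critical index for Bochner Riesz means, when the boundary is merely continuous. We shall also show that for almost every Euclidean domain the estimates known for smooth boundaries improve by a power of the eigenvalue.

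Let $\Omega$ be a relatively compact open subset of a smooth Riemannian manifold of dimension $n\ge2$, and let $\{e_j\}$ be a real orthonormal basis of $L^2(\Omega)$ with
$$(\Delta+\lambda_j^2)e_j=0,\qquad e_j\in H^1_0(\Omega).$$
We shall study the operators
$$\chi_{\lambda,w}f=\sum_{|\lambda_j-\lambda|\le w}\langle f,e_j\rangle e_j,\qquad
S^\delta_\lambda f=\sum_{\lambda_j\le\lambda}(1-\lambda_j^2/\lambda^2)^\delta\langle f,e_j\rangle e_j,$$
and we write $\chi_\lambda=\chi_{\lambda,1}$. For smooth boundaries Sogge \cite{S}, extending Grieser's bound \cite{G} for single eigenfunctions, proved that
\begin{equation}\label{smooth}
\|\chi_{\lambda,w}f\|_\infty\le C\lambda^{n/2}(w/\lambda)^{1/2}\|f\|_2,\qquad 1\le w\le\lambda .
\end{equation}
(He stated the case $w=1$, which implies the rest.) He deduced that the $S^\delta_\lambda$ are uniformly bounded on every $L^p$ when $\delta>(n-1)/2$.

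We call $\partial\Omega$ continuous if each of its points has a smooth chart in which $\Omega=\{x_n>\varphi(x')\}$ with $\varphi$ continuous. H\"older boundaries are defined similarly. Our first result contains \eqref{smooth} in the case $\alpha=1$.

\begin{theorem}\label{t1}
If $\partial\Omega$ is continuous, then
\begin{equation}\label{rough}
\|\chi_{\lambda,w}f\|_\infty\le C\lambda^{n/2}(w/\lambda)^{1/6}\|f\|_2,\qquad 1\le w\le\lambda .
\end{equation}
In particular,
\begin{equation}\label{Lq}
\|\chi_\lambda f\|_q\le C\lambda^{(n-\frac13)(\frac12-\frac1q)}\|f\|_2,\qquad 2\le q\le\infty .
\end{equation}
If $\partial\Omega$ is H\"older of order $0<\alpha\le1$, then \eqref{smooth} also holds with an extra factor $\lambda^{(1-\alpha)/\alpha}$ on the right.
\end{theorem}

\begin{theorem}\label{t2}
If $\partial\Omega$ is continuous and $1\le p\le\infty$, then the $S^\delta_\lambda$ are uniformly bounded on $L^p(\Omega)$ for
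$$\delta>\delta_*(p)=(n-\tfrac13)\,|\tfrac12-\tfrac1p|.$$
\end{theorem}

These exponents are sharp for every $n$, $p$ and $q$. Moreover, no modulus of continuity weaker than the Lipschitz one lowers the index $\delta_*(p)$.

\begin{theorem}\label{t3}
{\rm(a)} There is a bounded domain in $\R^n$, with boundary H\"older of order $2/5$, on which the exponent in \eqref{Lq} cannot be lowered for any $q$.

{\rm(b)} Let $\mu$ be nondecreasing, with $\mu(r)/r\to\infty$ as $r\to0$. There is a bounded domain in $\R^n$, whose boundary has modulus of continuity $O(\mu)$, on which the $S^\delta_\lambda$ fail to be uniformly bounded on $L^p$ whenever $0\le\delta<\delta_*(p)$. On this domain the exponent $1/6$ in \eqref{rough} cannot be raised.
\end{theorem}

For smooth boundaries the sharp $L^2\to L^q$ bounds are due to Smith and Sogge \cite{SS} when $n=2$ and to Gao, Zhang and Zhang \cite{GZZ} when $n\ge3$. The bound \eqref{smooth} also follows by reflection from Smith's theorem \cite{Sm} on Lipschitz metrics. Christianson and Toth \cite{CT} derived Grieser's bound from estimates for the mass in small balls, a route that we take as well. For continuous boundaries, the only earlier bounds we know are those valid on every open set: $\|\chi_\lambda\|_{L^2\to L^\infty}=O(\lambda^{n/2})$, and summability for $\delta>n|1/2-1/p|$ (see \cite{DOS}). Some hypothesis is needed to do better, as a disjoint union of shrinking balls shows.

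The proof of Theorem \ref{t1} rests on Rellich's identity. Chandler-Wilde and Monk \cite{CM} used the fact that a vertical multiplier gives a boundary term of one sign, however steep the graph is. We shall localize such a multiplier to the scale $\lambda^{-2/3}$, which is familiar from trace estimates \cite{T}. For H\"older boundaries we add a Morawetz multiplier, as in Perthame and Vega \cite{PV}. The examples are thin open pipes near their cutoff frequency, whose slow leakage is well known in physics \cite{W}.

Our other main result concerns typical boundaries. Sogge and Zelditch \cite{SZ} showed that $\|e_j\|_\infty=o(\lambda_j^{(n-1)/2})$ for generic metrics on a closed manifold, and the analogous problem with a boundary was raised in \cite{S}. We shall treat the version in which the metric is Euclidean and only the boundary varies.

Fix a smooth bounded domain $\Omega_0\subset\R^n$, a number $s\ge4$, and $0\le b\in C_0^\infty(\R^n)$ with $b\ge1$ on $[-1,1]^n$. With independent standard Gaussian vectors $\xi_{j,m}\in\R^n$, put
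\begin{equation}\label{Z}
Z(x)=\sum_{j\ge0}2^{-js}\sum_{m\in\mathbb{Z}^n}b(2^jx-m)\,\xi_{j,m}.
\end{equation}
Almost surely $Z\in C^k(\overline\Omega_0)$ for all $k<s$.

\begin{theorem}\label{t4}
There is a $c_n>0$, depending only on $n$, for which the following holds. Fix $\iota\in C^3(\overline\Omega_0;\R^n)$. Almost surely, if $\iota+Z$ is an embedding, then on $\Omega=(\iota+Z)(\Omega_0)$ we have
\begin{equation}\label{thin}
\|\chi_{\lambda,w}f\|_\infty\le C_\Omega\, w^{1/2}\lambda^{(n-1)/2}\|f\|_2,\qquad \lambda\ge1,\quad\lambda^{-c_n/s}\le w\le1 .
\end{equation}
In particular, $\|e_j\|_\infty\le C_\Omega\lambda_j^{\frac{n-1}2-\frac{c_n}{2s}}$ for all $j$.
\end{theorem}

Thus a power saving holds on a set of $C^k$ embeddings which is prevalent in the sense of \cite{HSY}, and so dense, for each finite $k\ge3$. The right side of \eqref{thin} has the correct size, by Weyl's law.

On closed manifolds, logarithmic gains were obtained by B\'erard \cite{B} in negative curvature and, for the Weyl remainder of typical metrics, by Canzani and Galkowski \cite{CG}. Ingremeau and Vogel \cite{IV} gained a power for random unitary conjugates of the Laplacian in negative curvature. Our proof needs no information on long billiard trajectories. It uses only that a wave leaving a point is spread over many pieces of the boundary, which give it independent phases. We exploit this by a complex displacement of the boundary, as in complex scaling, and a moment inequality in the spirit of Chatterjee \cite{C}.

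Several questions are left open. We have not found the sharp unit band exponent for $2/5<\alpha<1$, and we do not treat $\delta=\delta_*(p)$. The saving in Theorem \ref{t4} is not optimized and tends to zero as $s\to\infty$, and the theorem says nothing about Baire category.

Throughout, $C$ and $c$ are positive constants which may change from line to line, and $h=1/\lambda$. We fix a smooth nonincreasing function $\zeta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Functions in $H^1_0$ are extended by zero, and $\|\cdot\|$ and $\|\cdot\|_E$ denote $L^2$ norms. We also set
$$Ju=(u,h\nabla u),\qquad [u]^2=\sup_{y,\ \rho\ge h}\rho^{-1}\|Ju\|^2_{B(y,\rho)} .$$

\section{$L^\infty$ estimates for continuous boundaries}

In this section we shall deduce Theorem \ref{t1} from a result about smooth graphs. Let $a(x)$ be a real, symmetric, uniformly elliptic Lipschitz matrix on $\R^n$, and put
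$$H=-h\dv(a\nabla)-\lambda .$$

\begin{proposition}\label{p1}
Let $D$ be $\R^n$ or $\{x_n>\varphi(x')\}$, where $\varphi\in C^2$ is constant outside a compact set and $|\nabla\varphi|\le K$, $K\ge1$. For $u\in H^2\cap H^1_0(D)$,
\begin{equation}\label{mor}
[u]^2\le CK\bigl(\|Ju\|\,\|Hu\|+\|\nabla a\|_\infty\|Ju\|^2\bigr).
\end{equation}
If $\|Ju\|\le1$ and $\|Hu\|\le w$, with $1\le w\le\lambda$, then for all $y$
\begin{equation}\label{third}
\|u\|^2_{B(y,h)}\le C(hw)^{1/3}.
\end{equation}
The constants do not depend on $\varphi$.
\end{proposition}

\pf{Proposition \ref{p1}} We may take $u$ real. Let $\nu$ be the outer normal and $\mathcal L=h^2a\nabla u\cdot\nabla u-u^2$. For a vector field $X$ and a function $p$, integration by parts gives
\begin{multline}\label{rel}
2h^2\int a^{ij}\partial_iu\,\partial_jX^k\,\partial_ku=\int\mathcal L\dv X+h^2\int_{\partial D}(X\cdot\nu)\,a\nabla u\cdot\nabla u\\
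+h^2\int(Xa)\nabla u\cdot\nabla u+2h\int Hu\,Xu,
\end{multline}
\begin{equation}\label{lag}
\int p\,\mathcal L-h\int p\,u\,Hu=-h^2\int u\,a\nabla p\cdot\nabla u=\frac{h^2}2\int u^2\dv(a\nabla p).
\end{equation}

We start with \eqref{third}. After a translation and a bounded shear $x_n\to x_n+c\cdot x'$, which preserves graphs, we may assume that $y=0$ and $a^{jn}(0)=0$ for $j<n$. Let $\ell=(h^2/w)^{1/3}\in[h,1]$. Choose a nondecreasing $\psi_0\ge0$ with $\psi_0'\in C_0^\infty$ and $\psi_0'=1$ on $[-4,4]$, and take
$$X=\psi\,\partial_n,\qquad \psi=\psi_0\Bigl(\frac{x_n}{\ell+|x'|^2}\Bigr),\qquad p=\dv X=\partial_n\psi\ge0 .$$
The boundary term in \eqref{rel} is then nonpositive. On $\supp p$ we have $p\le C/(\ell+|x'|^2)$, while $|a^{jn}|^2\le C(\ell+|x'|^2)$ and $|\partial_j\psi|\le Cp|x'|$ for $j<n$. Hence $a\nabla\psi$ differs from $(0,\dots,0,a^{nn}p)$ by $O(p^{1/2})$. The left side of \eqref{rel} is therefore at least $c\int p|h\partial_nu|^2-C$.

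Since $hp\le C$ and $|\dv(a\nabla p)|\le C\ell^{-3}$, we conclude from \eqref{lag} that
$$\int p\,|h\partial_nu|^2\le C(w+h^2\ell^{-3})\le Cw .$$
Now $p\ge1/(2\ell)$ when $|x'|,|x_n|\le\ell$. So Sobolev's inequality in $x_n$ yields
$$\sup_{|x_n|\le\ell}\int_{|x'|\le\ell}u^2\,dx'\le C(\ell^{-1}+\ell^2h^{-2}w)\le C\ell^{-1}.$$
As $h/\ell=(hw)^{1/3}$, this gives \eqref{third}.

To prove \eqref{mor}, call the quantity in parentheses there $\mathcal E$. The choice $X=\partial_n$ shows that $\int_{\partial D}|h\nabla u|^2\le CK\mathcal E$. Next put the origin at any point and let
$$X=x\,(\rho^2+a(0)^{-1}x\cdot x)^{-1/2},\qquad\rho\ge h.$$
Replacing $a$ by $a(0)$ on the left of \eqref{rel} costs $C\mathcal E$, since $|\nabla X|\le C/|x|$. The integrand then becomes nonnegative, and it is at least $c\rho^{-1}|h\nabla u|^2$ on $B(0,2\rho)$. Using \eqref{lag} with $p=\dv X$, we get
$$\rho^{-1}\|h\nabla u\|^2_{B(0,2\rho)}\le CK\mathcal E+Ch\int(\rho+|x|)^{-2}|Ju|^2 .$$
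Also, \eqref{lag} with $p=\zeta(|x|/\rho)^2$ gives $\|u\|^2_{B(0,\rho)}\le C\|h\nabla u\|^2_{B(0,2\rho)}+Ch\mathcal E$.

Let $m$ be the supremum defining $[u]^2$, restricted to $\rho\ge C_0h$. These two inequalities give $m\le CK\mathcal E+Cm/C_0$. We take $C_0$ large and note that $[u]^2\le C_0m$. \qed

\pf{Theorem \ref{t1}} Let $f$ be real with $\|f\|=1$, and let $u$ be $\chi_{\lambda,w}f$ times a cutoff to a boundary chart. Extend the inverse metric to a matrix $a$ on $\R^n$, and extend $\varphi$ so that it is constant outside a compact set. Then $u\in H_0^1(D)$, where $D=\{x_n>\varphi\}$, and $\|Ju\|\le C$, $\|Hu\|_D\le Cw$.

By mollifying, we find a smooth $\varphi_1$ with $\varphi\le\varphi_1\le\varphi+h^2$. In the H\"older case we can arrange that $|\nabla\varphi_1|\le K=C\lambda^{2(1-\alpha)/\alpha}$. Put $D_1=\{x_n>\varphi_1\}$.

The translate $\tilde u=u(x',x_n-h^2)$ lies in $H_0^1(D_1)\subset H^1_0(D)$, and $\|u-\tilde u\|\le Ch$. If $q(v)=\int(h^2a\nabla v\cdot\nabla v-v^2)$, then
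$$q(u-\tilde u)=q(\tilde u)-q(u)+2h\int_D(u-\tilde u)Hu=O(h^2w).$$
Thus $\|J(u-\tilde u)\|^2\le Ch^2w$.

Let $u_1$ be the orthogonal projection of $u$ onto $H^1_0(D_1)$ for the form $q+2\|\cdot\|^2$. Then $\|J(u-u_1)\|^2\le Ch^2w$ as well, and $Hu_1=Hu+2\lambda(u-u_1)$ in $D_1$. So $u_1\in H^2(D_1)$ and $\|Hu_1\|\le Cw$, and Proposition \ref{p1} applies to $u_1$. In interior charts it applies to $u$ directly. Hence
\begin{equation}\label{ball}
\|\chi_{\lambda,w}f\|^2_{B(y,h)}\le C\min\{(hw)^{1/3},Khw\}.
\end{equation}

Let $\mathcal N$ be the $L^2\to L^\infty$ norm of $\chi_{\lambda,w}$, which is finite. If $v=\chi_{\lambda,w}f$, then $\|\Delta v\|_\infty\le4\lambda^2\mathcal N$. The local maximum principle (\cite{GT}, Theorem 8.25) requires no boundary regularity, and it gives
$$|v(y)|\le C\rho^{-n/2}\|v\|_{B(y,\rho)}+C\rho^2\|\Delta v\|_\infty .$$
If $\rho$ is a small multiple of $h$, the last term is at most $\mathcal N/2$. Both $L^\infty$ bounds now follow from \eqref{ball}, and \eqref{Lq} follows by interpolation. \qed

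\section{Estimates for Bochner Riesz means and their sharpness}

In this section we shall prove Theorems \ref{t2} and \ref{t3}. The first follows from \eqref{rough} by the finite propagation speed argument of \cite{S}.

\pf{Theorem \ref{t2}} Let $\mathcal P=\sqrt{-\Delta}$ and $\lambda\ge1$. The Fourier transform of $(1-\tau^2)_+^\delta$ is a sum of $e^{\pm it}$ times symbols of order $-1-\delta$. A dyadic partition in $t$ therefore writes this function as $\sum_{j\ge0}m_j$, where $m_j$ is even, $\hat m_j$ is supported in $|t|\le2^{j+1}$, and
$$|m_j(\tau)|\le C_N2^{-j\delta}\bigl(1+2^j\bigl|1-|\tau|\bigr|\bigr)^{-N}.$$
Summing the dual of \eqref{rough} over bands of width $w=\max\{1,2^{-j}\lambda\}$ gives
$$\|m_j(\mathcal P/\lambda)\|_{L^1\to L^2}\le C2^{-j\delta}\lambda^{n/2}(w/\lambda)^{1/6}.$$
For fixed $y$ the kernel $m_j(\mathcal P/\lambda)(\cdot,y)$ is supported in a set of volume $O(w^{-n})$. So the $L^1$ operator norm is $O(2^{j(n/2-1/6-\delta)})$, while the $L^2$ norm is $O(2^{-j\delta})$. By interpolation and duality the $L^p$ norm is $O(2^{j(\delta_*(p)-\delta)})$, which is summable. \qed

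\medskip
We turn to the examples. Let $\Sigma\subset\R^{n-1}$ be the ball about the origin whose first Dirichlet eigenvalue is $1$, and let $\phi$ be the corresponding eigenfunction. For large $L$, put
$$R=L^3,\quad P_L=\{-L<x_n\le0,\ x'\in(1+x_n/R)\Sigma\},\quad D_L=P_L\cup\{x_n>0\}.$$
Thus $D_L$ is the region above a graph of depth $L$ and Lipschitz constant $O(R)$.

\begin{proposition}\label{p2}
There are $k=1+O(L^{-2})$ and $u\in H_0^1(D_L)$, supported in $|x|\le R$, such that $-R(\Delta+k^2)u=f+g$ and
\begin{gather*}
\|u\|+\|f\|\le C,\qquad |\supp f|\le CL,\qquad |g|\le CR^{-n/2}1_{\{|x|\le R\}},\\
\|u\|_{P_L}\ge c,\qquad |\Im\langle g,u\rangle|\ge c .
\end{gather*}
\end{proposition}

\pf{Proposition \ref{p2}} Let $k^2$ be the lowest Dirichlet eigenvalue of $-\partial_t^2+(1+t/R)^{-2}$ on $(-L,0)$, and let $v$ be the eigenfunction with $v'(0)=-1$. After subtracting $1$ and rescaling to $(-1,0)$, the operator tends to $-\partial_t^2-2t$. Hence $k^2=1+O(L^{-2})$, $|v'|\le C$ and $\int v^2\approx R$.

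Put $u_0=v(x_n)\phi(x'/(1+x_n/R))$ in $P_L$, and $u_0=0$ elsewhere. Then $(\Delta+k^2)u_0=O(R^{-1})$ inside the pipe, and $\partial_nu_0$ jumps by $\phi$ across its mouth $\Sigma\times\{0\}$.

To cancel the jump, let $\mathcal T$ be the space of functions in $H^{1/2}(\R^{n-1})$ supported in $\overline\Sigma$. This is also the domain of $(-\Delta_\Sigma)^{1/4}$. Let $A_-=(-\Delta_\Sigma-1)^{1/2}$, and let $A_+$ be the Fourier multiplier $(|\xi'|^2-k^2)^{1/2}$, with $(-1)^{1/2}=-i$.

The map $A_++A_-:\mathcal T\to\mathcal T^*$ is a compact perturbation of a coercive one, and it is norm continuous in $k$. It is injective, since $\Im\langle A_+\tau,\tau\rangle=0$ forces the entire function $\hat\tau$ to vanish on a ball. So $(A_++A_-)\tau=\phi$ has a solution $\tau$. As $L\to\infty$ this converges in $\mathcal T$, and $|\Im\langle A_+\tau,\tau\rangle|\ge c$.

Let $W_\pm=e^{-|x_n|A_\pm}\tau$ for $\pm x_n>0$. The function $W_+$ is a double layer potential, so $|W_+|+|\nabla W_+|\le C|x|^{-(n-1)/2}$ for large $|x|$. The function $W_-$ is a multiple of $\phi$ plus an exponentially decaying term. Define
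$$u_1=\begin{cases}\zeta(2|x|/R)\,W_+(x),&x_n>0,\\ \zeta(-2x_n/L)\,W_-\bigl(x'/(1+x_n/R),x_n\bigr),&x\in P_L.\end{cases}$$
Then $\|u_1\|^2\le CR$ and $\|u_1\|^2_{H^1(P_L)}\le CL$.

The jumps now cancel, and $(\Delta+k^2)(u_0+u_1)=f_0+g_0$, where $g_0=[\Delta,\zeta(2|x|/R)]W_+$ and $f_0$ is supported in $\overline P_L$. We have $|g_0|\le CR^{-(n+1)/2}$, and Green's formula in $x_n>0$ gives
$$\Im\langle g_0,u_1\rangle=\Im\langle A_+\tau,\tau\rangle .$$
In the pipe, the change of variables, the cutoff and the difference $k^2-1$ each contribute $O(L^{-2}L^{1/2})$ to the $H^{-1}(D_L)$ norm of $f_0$. The contribution of $u_0$ is smaller. So this norm is $O(R^{-1/2})$.

Finally, let $u_2$ be $(1-\Delta)^{-1}f_0$ times a cutoff to the unit neighborhood of $P_L$. Adding $u_2$ replaces $f_0$ by a function supported in that neighborhood, with $L^2$ norm $O(R^{-1/2})$. Thus $u=R^{-1/2}(u_0+u_1+u_2)$ has the required properties. \qed

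\pf{Theorem \ref{t3}} Take disjoint balls of radii $2\rho_j\to0$, centered near the middle of the bottom face of a cube. At the $j$-th center attach the pipe $P_{L_j}$, dilated by $\rho_j/R_j$, where $L_j\to\infty$. Call the resulting domain $\Omega$. Transplant the functions of Proposition \ref{p2} by unitary dilations, to get $u_j$, $f_j$ and $g_j$. Then
$$\mathcal H_ju_j=f_j+g_j,\qquad\mathcal H_j=-R_j\bigl((\rho_j/R_j)^2\Delta+k_j^2\bigr).$$

(a) Let $\rho_j=c2^{-j}$ and $L_j=2^{j^2}$, for large $j$. The $j$-th graph has slope $O(L_j^3)$ and depth $\rho_jL_j^{-2}$, so its $C^{2/5}$ seminorm is bounded. With $\Lambda_j=k_jR_j/\rho_j$ we have $\|(\Delta+\Lambda_j^2)u_j\|\le C\Lambda_j/\rho_j$. Therefore $\chi_{\Lambda_j,C_1/\rho_j}u_j$ has norm at least $c$ on the $j$-th pipe, if $C_1$ is large. One of its unit band components then has norm at least $c\rho_j$ there. The pipe has volume $O(\Lambda_j^{1/3-n})$ and $\rho_j=\Lambda_j^{-o(1)}$, so (a) follows from H\"older's inequality.

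(b) Let $L_j=j$, and take $\rho_j$ so small that $R_jr\le\mu(r)$ for $r\le\rho_j$. Then $\partial\Omega$ has the stated modulus of continuity. Suppose that the $S_\lambda^\delta$ are uniformly bounded on $L^p$ for some $0\le\delta<\delta_*(p)$. By duality we may assume that $p<2$.

Any $F\in C_0^\infty(\R)$ can be written as $F(E)=\int F_\delta(s)(s-E)^\delta_+\,ds$. Here $F_\delta$ is a fractional derivative of order $1+\delta$, which is integrable and vanishes for large positive $s$. Since $(s-\mathcal H_j)_+^\delta$ is $(s+R_jk_j^2)_+^\delta$ times a Bochner Riesz mean,
$$|\langle F(\mathcal H_j)f_j,g_j\rangle|\le CR_j^\delta\|f_j\|_p\|g_j\|_{p'}\le CR_j^\delta(L_j/R_j^n)^{\frac1p-\frac12}\to0 .$$
By approximation, the left side tends to zero for every continuous $F$ vanishing at infinity.

Take $F=E/(E^2+\epsilon^2)$ and $G=\epsilon^2/(E^2+\epsilon^2)$, so that $u_j=F(\mathcal H_j)(f_j+g_j)+G(\mathcal H_j)u_j$. As $\langle g_j,F(\mathcal H_j)g_j\rangle$ is real,
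$$c\le|\Im\langle g_j,u_j\rangle|\le C\|G(\mathcal H_j)g_j\|+o(1).$$
On the other hand,
$$\|G(\mathcal H_j)g_j\|^2=\langle G^2(\mathcal H_j)(\mathcal H_ju_j-f_j),g_j\rangle\le C\epsilon+o(1).$$
For small $\epsilon$ this is a contradiction. The last assertion of (b) follows, since a larger exponent in \eqref{rough} would lower the index in the proof of Theorem \ref{t2}. \qed

\section{$L^\infty$ estimates for random domains}

In this section we shall prove Theorem \ref{t4}. From now on $H=-h\Delta-\lambda$, the letter $\delta$ is used for defining functions of boundaries, and $\lessapprox$ means $\le$ up to a factor $C(\log\lambda)^C$. Write $\Phi=\iota+Z$. It is enough to work on the event
\begin{equation}\label{A}
\|\Phi\|_{C^3(\overline\Omega_0)}\le A,\qquad|\Phi(x)-\Phi(y)|\ge|x-y|/A\quad\text{on }\overline\Omega_0,
\end{equation}
and constants may depend on $A$, $s$, $b$ and $\Omega_0$.

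Let $N=5n$. For large $\lambda$ we choose $\eta$ so that, with
\begin{equation}\label{par}
\theta=\eta^N,\quad\varepsilon=\theta^N,\quad t=\varepsilon^N,\quad r=t^N,\quad d=\varepsilon r,\quad\sigma=r^s/h,\quad M=1/\eta,
\end{equation}
the number $r$ is a power of $2$ and $\sigma\approx\theta^{-2}$. Then $h\le r^4$ and $\sigma^2Mh/d^2\le r$. Also $\eta\le\lambda^{-2c_n/s}$, where $c_n=1/(4N^4)$. The theorem will follow from the next result.

\begin{proposition}\label{p3}
Let $0<c_0\le1$ and $f=h^{-n/2}1_{B(x,c_0h)}$. There is a constant $C$ such that the probability that \eqref{A} holds and
$$\Im\int_\Omega f\,(H-i\eta)^{-1}f>Ch$$
is $O(\lambda^{-p})$ for every $p$, uniformly in $x\in\R^n$.
\end{proposition}

To see this, let $\mathcal N$ be the $L^2\to L^\infty$ norm of $\chi_{\lambda,\eta}$. A normalized function in its range has Laplacian $O(\lambda^2\mathcal N)$, and so gradient $O(\lambda\mathcal N)$, by elliptic regularity in $C^2$ domains. If $c_0$ is small, it follows that
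$$\mathcal N^2\le Ch^{-n}\max_x\|\chi_{\lambda,\eta}f\|^2\le Ch^{-n}\eta\max_x\Im\int f(H-i\eta)^{-1}f,$$
where $x$ runs over $O(\lambda^n)$ points of $c_0h\mathbb Z^n$. By the Borel--Cantelli lemma, almost surely on \eqref{A} we have $\mathcal N^2\le C\eta\lambda^{n-1}$ whenever $\lambda^2$ is a large integer. Covering a band of width $w$ by $O(w/\eta)$ such bands gives \eqref{thin}.

For Proposition \ref{p3} we need three lemmas. The first is the source of the cancellation.

\begin{lemma}\label{prob}
Let $\omega_Q$ be at most $\lambda^C$ independent standard Gaussians, each conditioned to lie in $[-M,M]$, where $M\ge\lambda^c$. Let $F=F_0+\sum_QF_Q$ be a $C^1$ function of $\omega$. Suppose that for each $Q$, with the other variables fixed, $F$ and $F_Q$ extend holomorphically to $\omega_Q\in[-M,M]+i[0,1]$, with
\begin{equation}\label{hol}
|F|\le\lambda^C,\qquad|F_Q|\le\lambda^Ce^{-M\Im\omega_Q}.
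\end{equation}
Put $S^2=\sum|F_Q|^2$ and $\Gamma=\sum|\partial F/\partial\omega_Q|$. Then, for even $p$,
$$\|F\|_{L^p}\le C_p\bigl(\|F_0\|_{L^p}+\|S\|_{L^p}^{2/3}\|\Gamma\|_{L^p}^{1/3}+\lambda^{-1}\bigr).$$
\end{lemma}

\pf{Lemma \ref{prob}} A complex function $Y$ of one variable satisfies
$$|Y(\omega)-Y(0)|^2\le8\Bigl|\int_0^\omega|Y||Y'|\Bigr|.$$
Indeed, if the endpoints of a plane curve are $2l$ apart, one of them has modulus at least $l$, and the arc of length $l$ starting there contributes at least $l^2/2$. A Gaussian tail is bounded by a multiple of the density, so this gives $\E|Y-\E Y|^2\le C\,\E|Y||Y'|$.

Let $p=2k$, $Y=F^k$ and $X=\|F\|_{L^p}$, and let $\E_Q$ denote integration in $\omega_Q$. By the last inequality,
$$\sum_Q\E|Y-\E_QY|^2\le C_p\,\E\,\Gamma|F|^{p-1}\le C_p\|\Gamma\|_{L^p}X^{p-1}.$$
Deforming $[-M,M]$ to the other three sides of the rectangle shows that $\E_Q(F_QF^{k-1})=O(\lambda^{Ck}e^{-M})$. Therefore
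\begin{align*}
X^p&=\E\,F_0F^{k-1}\overline Y+\sum_Q\E\,F_QF^{k-1}\overline{(Y-\E_QY)}+O(\lambda^{-p})\\
&\le\|F_0\|_{L^p}X^{p-1}+C_p\|S\|_{L^p}\|\Gamma\|_{L^p}^{1/2}X^{p-3/2}+C_p\lambda^{-p},
\end{align*}
which implies the lemma. \qed

\begin{lemma}\label{res}
Either let $D$ be as in Proposition \ref{p1} with $K=1$, and $h\le\eta_0\le1$, or let $D$ be a bounded $C^2$ domain, and $\eta_0=1$. Let $T$ and $T'$ be operators of the form $\rho^{-1/2}1_{B(y,\rho)}J$, $\rho\ge h$. In the bounded case we also allow $d^{-1/2}1_{\{|\delta|\le4d\}}\,h\nabla\delta\cdot\nabla$, where $\delta\in C^2(\overline D)$ vanishes on $\partial D$. Then
$$\|T(H\pm i\eta_0)^{-1}\|\le C\eta_0^{-1/2},\qquad\|T(H\pm i\eta_0)^{-1}T'^*\|\lessapprox1,$$
with constants depending only on $n$ and, in the bounded case, on $C^2$ bounds for $D$ and $\delta$.
\end{lemma}

\pf{Lemma \ref{res}} We claim that $\|T1_I(H)\|^2\le C\eta_0$ for intervals $I\subset[-\lambda/2,\lambda/2]$ of length $\eta_0$. Changing $\lambda$ by a bounded factor, we may center $I$ at $0$. For balls the claim follows from \eqref{mor}, with a partition of unity in the bounded case. For the layer use \eqref{rel} with $X=(\psi_0(\delta/d)-\psi_0(0))\nabla\delta$. There is no boundary term, and $\dv X=p+O(1)$ with $|\nabla p|\le Cd^{-2}\le C/h$, so \eqref{lag} applies.

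We now sum over $I$. On the spectral subspace $|H|\ge\lambda/2$ the operator $J(H\pm i\eta_0)^{-1}J^*$ has norm $O(h)$. This suffices, since $|Tu|\le Ch^{-1/2}|Ju|$. \qed

\medskip
The third lemma says that a wave leaving a point near the boundary travels radially and is not concentrated in any direction. We write $\hat y=y/|y|$.

\begin{lemma}\label{wave}
Let $t^2/10\le\ell\le t$ and $|x|\le C\ell^2$. Let $D$ be $\R^n$ or $\{y_n>\varphi(y')\}$, where $\varphi$ is supported in $|y'|\le8\ell$ and $|\nabla^j\varphi|\le C\ell^{2-j}$ for $j\le3$. Let $U=(H-i\eta)^{-1}f$ on $D$. Then
\begin{gather}
\Im\int fU\le Ch,\qquad[U]^2\lessapprox h,\qquad\|(h\nabla-i\hat y)U\|^2\lessapprox\ell^2h,\label{U1}\\
\|JU\|^2_{B(y,\vartheta|y|)}\lessapprox\vartheta^n|y|h,\qquad|y|\ge\ell,\quad\varepsilon^2\le\vartheta\le\theta^2.\label{U2}
\end{gather}
On $D\setminus B(0,C\ell)$, $U$ is the resolvent of $\R^n$ applied to a distribution supported in $B(0,C\ell)$, with $H^{-1}$ norm at most $\lambda^C$.
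\end{lemma}

\pf{Lemma \ref{wave}} The first two bounds, and $\eta\|JU\|^2\le Ch$, follow from Lemma \ref{res}. By \eqref{rel} with $X=\partial_n$ they imply $\int_{\partial D}|h\nabla U|^2\lessapprox h$.

Next we use a multiplier of Morawetz--Ludwig and Ikebe--Sait\=o type \cite{ML,IS}. Combining \eqref{rel} for $X=y$ with the equation tested against $\overline U$ and $|y|\overline U$ gives
\begin{multline*}
\int(1+\eta|y|)\,|(h\nabla-i\hat y)U|^2=\int_{\partial D}(y\cdot\nu)|h\nabla U|^2-\eta h^2\Re\int\overline U\,\hat y\cdot\nabla U\\
+\Re\int f\,\bigl(2y\cdot(h\nabla-i\hat y)U+h(n-1+\eta|y|)U\bigr).
\end{multline*}
The integrals converge because $U$ decays exponentially. Since $|y\cdot\nu|\le C\ell^2$ on $\partial D$ and $|y|\le C\ell^2$ on $\supp f$, the last bound in \eqref{U1} follows.

For the rest we flatten the boundary, if there is one, by
$$\Theta(y)=y+\zeta(y_n/\ell)\bigl(-y_n\nabla\varphi(y'),\varphi(y')\bigr),\qquad y_n\ge0,$$
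and let $V$ be the odd extension of $U\circ\Theta$. We have $|\nabla^j(\Theta-\mathrm{id})|\le C\ell^{2-j}$ for $j\le2$, and $\partial_n\Theta$ is normal to $\partial D$. So $V$ solves an equation $\lambda J^*mJV=f_1$ on $\R^n$, where the matrix $m$ is uniformly Lipschitz and has its Euclidean value outside $B(0,C\ell)$. Here $f_1=O(h^{-n/2})$ is supported in two balls of radius $Ch$. This proves the last statement of the lemma. Also $[V]^2\lessapprox h$, and $V$ obeys the last bound in \eqref{U1} on $|y|\ge\ell/2$.

Fix $y$ and $\vartheta$, and note that $\ell\le\vartheta^{n+2}$. Let $\psi$ be a smooth probability density supported in the unit ball, and set
$$\beta_0(\xi)=\hat\psi\Bigl(\frac{\xi-\hat y}{24\vartheta}\Bigr),\qquad1-\beta(\xi)=(1-\beta_0(\xi))(1-\beta_0(\xi',-\xi_n)).$$
Write $\beta$ also for the operator $\beta(-ih\nabla)$. It preserves odd functions, and its kernel is $O((\vartheta/h)^n)$ and supported in $B(0,h/\vartheta)$. Thus $\|\beta f_1\|\le C\vartheta^{n/2}$, and $\beta f_1$ is supported in two balls of radius $Ch/\vartheta$. The commutator $\lambda(m\beta-\beta m)$ has norm $O(1/\vartheta)$ and is localized to $B(0,C\ell)$. Applying Lemma \ref{res} to the equation for $\beta V$, we find that
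$$[\beta V]\lessapprox(h/\vartheta)^{1/2}\vartheta^{n/2}+\ell\vartheta^{-1}[V]\lessapprox(\vartheta^{n-1}h)^{1/2}.$$

Let $\chi$ be a cutoff to $B(y,3\vartheta|y|)$ which equals $1$ on $B(y,2\vartheta|y|)$. On its support $|\hat z-\hat y|\le6\vartheta$. Since $|1-\beta(\xi)|\le|\xi-\hat y|/(12\vartheta)$, we get
$$\|\chi V\|\le\|\chi\beta V\|+\tfrac12\|\chi V\|+\frac C\vartheta\|\chi(h\nabla-i\hat z)V\|+\frac{Ch}{\vartheta^2|y|}\|V\|_{B(y,4\vartheta|y|)}.$$
Hence $\|\chi V\|^2\lessapprox\vartheta^n|y|h$. Together with the last bound in \eqref{U1}, which controls the gradient, this proves \eqref{U2}. \qed

\pf{Proposition \ref{p3}} We first choose the random variables. Let $\Phi_0$ be $\Phi$ without the terms of \eqref{Z} for which $2^{-j}=r$. Outside an event of probability $O(\lambda^{-\infty})$, the relevant vectors $\xi_{j,m}$ have length at most $M$. The omitted terms are then $O(Mr)$ in $C^3$ and $O(r^2)$ in $C^1$. So we may condition on $\Phi_0$ and assume that it satisfies \eqref{A} with $2A$.

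Whenever the support of $b(\cdot/r-m)$ meets $\partial\Omega_0$, pick a point of the intersection. Let $y_m$ be its image under $\Phi_0$, and let $\nu_m$ be the outer normal of $\Phi_0(\Omega_0)$ there. We distinguish two cases.
\begin{itemize}
\item[I.] If $\operatorname{dist}(x,\Phi_0(\partial\Omega_0))>t^2$, call all these $m$ active, and put $\ell=t^2/10$.
\item[II.] Otherwise call $m$ active if $|y_m-x|>10t$, and put $\ell=t$.
\end{itemize}
We denote active indices by $Q$ and set $\omega_Q=\xi_{j,Q}\cdot\nu_Q$. We condition on all the remaining components, which we may take to be bounded by $M$, and on $|\omega_Q|\le M$.

Let $\Phi_*$ and $\Omega_*$ be the embedding and the domain for $\omega=0$. Let $\delta$ be a $C^2$ function, positive in $\Omega_*$, which is the signed distance near $\partial\Omega_*$ and is bounded away from zero elsewhere. Then $\Omega=\Psi_\omega(\Omega_*)$, where
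$$\Psi_\omega=\mathrm{id}+\sigma h\sum_Q\omega_Q\,c_Q\,\nu_Q,\qquad c_Q=b_Q\,\zeta(\delta/2d),\qquad b_Q=b(\Phi_*^{-1}/r-Q),$$
since $\Psi_\omega\circ\Phi_*=\Phi$ on $\partial\Omega_0$. Note that
\begin{equation}\label{Psi}
|\nabla^i(\Psi_\omega-\mathrm{id})|\le C\sigma Mhd^{-i}\le Crd^{2-i},\qquad i\le2 .
\end{equation}

In Case I we may assume that $x\in\Omega_*$. We put the origin at $x$ and take $D=\R^n$. In Case II we put the origin at the point of $\partial\Omega_*$ nearest to $x$, with the $y_n$ axis along the inner normal. We then obtain $D$ by multiplying the graph function of $\partial\Omega_*$ by $\zeta(|y'|/4\ell)$. In both cases $D$ agrees with $\Omega$ in $B(0,4\ell)$, and $\Psi_\omega$ is the identity there.

Let $U$ be as in Lemma \ref{wave}, and let $u=(H-i\eta)^{-1}f$ on $\Omega$. Put
$$F(\omega)=h^{-1}\int f\,(u-U),\qquad\mathcal B^2=(1+|F|)/\eta .$$
By \eqref{U1}, it suffices to show that $|F|\le1$ outside an event of probability $O(\lambda^{-\infty})$.

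\medskip\noindent{\it Bounds for $u$.} We have $\|u\|^2=\eta^{-1}\Im\int fu\le Ch\mathcal B^2$ and $u=(H-i)^{-1}(f+i(\eta-1)u)$. Let $v=(\det D\Psi_\omega)^{1/2}u\circ\Psi_\omega$ and $\partial_\delta=\nabla\delta\cdot\nabla$. By Lemma \ref{res} and \eqref{Psi},
\begin{equation}\label{v}
[u]^2+[v]^2+d^{-1}\|h\partial_\delta v\|^2_{\{\delta\le4d\}}\lessapprox h\mathcal B^2 .
\end{equation}
Hadamard's variational formula, followed by \eqref{rel} with a transversal field, gives
\begin{equation}\label{Gamma}
\Gamma=\sum_Q\Bigl|\frac{\partial F}{\partial\omega_Q}\Bigr|\le\frac{C\sigma}h\int_{\partial\Omega}|h\nabla u|^2\le\frac{C\sigma}h\int\bigl(|f||Ju|+|Ju|^2\bigr)\lessapprox\sigma\mathcal B^2 .
\end{equation}

\medskip\noindent{\it Removing grazing directions.} Fix $R_0$ with $\Omega_*\subset B(0,R_0)$. Let $E(\theta)$ be the set of unit vectors $e$ for which
$$|\delta(\rho e)|\le\theta^2\rho\quad\text{and}\quad|e\cdot\nabla\delta(\rho e)|\le\theta\qquad\text{for some }\rho\in[\ell,R_0].$$
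Such a ray stays in $\{|\delta|\le C\theta^2\rho\}$ for a length $\theta\rho$, and this set meets $B(0,4\rho)$ in volume $O(\theta^2\rho^n)$. Summing over dyadic $\rho$, we get $|E(\theta)|\lessapprox\theta$. The $3\theta^2$-neighborhood of $E(\theta)$ lies in $E(C\theta)$, so it obeys the same bound. Choose a smooth $\gamma$ on the sphere which vanishes near $E(\theta)$, equals $1$ off its $\theta^2$-neighborhood, and satisfies $|\nabla^i\gamma|\le C\theta^{-2i}$.

Let $e\notin E(\theta)$. In Case II, Taylor's formula gives $|e\cdot\nabla\delta(\rho e)|\le|\delta(\rho e)|/\rho+C\rho$, and hence $|\delta(\rho e)|>\theta^2\rho$ for $\ell\le\rho\le c\theta$. So in both cases $|\delta(\rho e)|>4d$ for $\ell\le\rho\le4\ell$. Also, $\rho\mapsto\delta(\rho e)$ has no critical value in $[-4d,4d]$ for $\ell\le\rho\le R_0$.

Let $\mathcal V$ be the set of points $\rho e$, with $\rho\ge\ell$ and $e\notin E(\theta)$, such that $\delta>0$ on the segment $[\ell e,\rho e]$. Define on $\Omega_*$
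$$\kappa(y)=\zeta(|y|/\ell)+\bigl(1-\zeta(|y|/\ell)\bigr)\,\gamma(\hat y)\,\bigl(1-\zeta(\delta/d)\bigr)1_{\mathcal V}(y).$$
If $\delta(\rho e)\ge d$, the minimum of $\delta$ on the segment cannot lie in $[-4d,d)$. So $1_{\mathcal V}$ is locally constant on the support of the factors multiplying it. Thus $\kappa\in C^2$ and $|\nabla^i\kappa|\le Cd^{-i}$. For the same reason,
\begin{equation}\label{trans}
\hat y\cdot\nabla\delta(y)<-\theta\qquad\text{if }y\in\mathcal V\text{ and }\delta(y)\le2d .
\end{equation}
In Case II these points have $|y|\ge c\theta$, and $\mathcal V$ lies in the cone $y_n\ge\theta^2|y|/2$, well inside $D$.

\medskip\noindent{\it Decomposition of $F$.} Let $\kappa_\omega=\kappa\circ\Psi_\omega^{-1}$ and $U_\omega=U\circ\Psi_\omega$. Green's formula for $u$ and $\kappa_\omega U\in H_0^1(\Omega)$ gives
$$F=\int_\Omega u\,(2\nabla\kappa_\omega\cdot\nabla U+U\Delta\kappa_\omega).$$
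By \eqref{U1}, \eqref{Psi} and \eqref{v}, this equals $2\int_{\Omega_*}v\,\nabla\kappa\cdot\nabla U_\omega$ up to an error $\lessapprox r\mathcal B$. Write $\nabla\kappa=W_1+W_2+W_3$, according as the derivative falls on $\zeta(|y|/\ell)$, on $\gamma$, or on $\zeta(\delta/d)$.

We have $W_1=(1-\gamma)\nabla(\zeta(|y|/\ell))$. Its support is covered by $\lessapprox\theta^{1-2n}$ balls of radius $\theta^2\ell$, so $\|JU\|^2\lessapprox\theta\ell h$ there, by \eqref{U2}. Hence $W_1$ contributes $\lessapprox\theta^{1/2}\mathcal B$.

The field $W_2$ is orthogonal to $\hat y$, is $O(\theta^{-2}/|y|)$, and vanishes for $|y|\le\ell$. By the last bound in \eqref{U1}, it contributes $\lessapprox\theta^{-2}\ell^{1/2}\mathcal B$.

In the term with $W_3$ we move the derivative onto $v$, with an error $\lessapprox hd^{-2}\mathcal B$. Partition $\supp W_3$ into sets $P_Q\subset\{b_Q\ge1\}$, with $Q$ active, and define
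$$F_Q=-2\int_{P_Q}U_\omega\,W_3\cdot\nabla v,\qquad F_0=F-\sum_QF_Q .$$
We have shown that
\begin{equation}\label{F0}
|F_0|\lessapprox\theta^{1/2}\mathcal B .
\end{equation}

For $y\in P_Q$, the ball $B(y,\varepsilon^2|y|)$ lies in $D$ and misses $\supp f$. Apply \eqref{mor} on $\R^n$ to $U$ times a cutoff to this ball. With \eqref{U2}, this gives $\|U_\omega\|^2_{P_Q}\lessapprox\varepsilon^2rh$. Since $|W_3\cdot\nabla v|\le Cd^{-1}|\partial_\delta v|$, we obtain from \eqref{v}
\begin{equation}\label{S}
S^2=\sum_Q|F_Q|^2\lessapprox(hd)^{-2}\cdot\varepsilon^2rh\cdot dh\mathcal B^2=\varepsilon\mathcal B^2 .
\end{equation}

\medskip\noindent{\it Complex displacements.} It remains to verify \eqref{hol}. The function $v$ solves $(H_\omega-i\eta)v=f$, where $H_\omega$ is given on $H_0^1(\Omega_*)$ by the bilinear form
$$h\int\nabla_\omega v\cdot\nabla_\omega v'-\lambda\int vv',\qquad\nabla_\omega=(D\Psi_\omega)^{-T}\bigl(\nabla-\tfrac12\nabla\log\det D\Psi_\omega\bigr).$$
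This form is holomorphic for $|\omega_Q|<2M$. On $\supp c_Q$ we have
$$\nu_Q=-\nabla\delta+O(r),\qquad\nabla c_Q=-d^{-1}m_Q\nabla\delta+O(r^{-1}),$$
where $m_Q=\frac12b_Q|\zeta'(\delta/2d)|$. Up to $O(\sigma^2Mhd^{-2})\int_{\supp c_Q}|Jv||Jv'|$, the derivative of the form in $\omega_Q$ is
$$-\sigma h^2\int\bigl((\nu_Q\cdot\nabla v)(\nabla c_Q\cdot\nabla v')+(\nabla c_Q\cdot\nabla v)(\nu_Q\cdot\nabla v')\bigr).$$

Put $T_1=d^{-1/2}1_{\supp c_Q}h\partial_\delta$ and $T=(T_1,\,r^{-1/2}1_{\supp c_Q}J)$. Let $\omega'$ be obtained from a real $\omega$ by adding $i\tau$ to $\omega_Q$, where $0\le\tau\le1$. Since $r^2\le d=\varepsilon r$, the preceding formulas show that
$$H_{\omega'}=H_\omega-2i\sigma\tau\,T_1^*m_QT_1+T^*\mathcal RT,\qquad\|\mathcal R\|\le C\sigma\varepsilon^{1/2}.$$

Suppose that $(H_{\omega'}-i\eta)v=g\in L^2$. Taking imaginary parts gives
$$\eta\|v\|^2+2\sigma\tau\|m_Q^{1/2}T_1v\|^2\le\|g\|\|v\|+C\sigma\varepsilon^{1/2}\|Tv\|^2 .$$
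By \eqref{Psi}, Lemma \ref{res} applies to $T$ and $(H_\omega-i)^{-1}$. It yields
$$\|Tv\|^2\lessapprox\|g\|^2+\|v\|^2+\sigma^2\tau^2\|m_Q^{1/2}T_1v\|^2+\sigma^2\varepsilon\|Tv\|^2 .$$
Since $\eta^{-1}\le\sigma$ and $\sigma^2\varepsilon^{1/2}\le C\theta$, the two inequalities imply that $\|v\|\le C\eta^{-1}\|g\|$. The real part of the equation gives the same bound for $Jv$. The operator $H_{\omega'}-i\eta$ is Fredholm of index zero, so it is invertible. Therefore $v$ and $F=h^{-1}\int f(v-U)$ extend holomorphically in $\omega_Q$, with polynomial bounds.

For $y\in P_Q$ we have $\Psi_{\omega'}(y)=\Psi_\omega(y)+i\tau\sigma h\,b_Q(y)\nu_Q$. Near $y$, the function $U$ is the resolvent of $\R^n$ applied to a source of polynomial size. This source is supported in $B(0,h)$ in Case I and in $B(0,C\ell)$ in Case II. If $y'$ lies in its support, then \eqref{trans} shows that
$$(\Psi_\omega(y)-y')\cdot\nu_Q\ge\tfrac12\theta\,|\Psi_\omega(y)-y'| .$$
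The kernel of this resolvent, a Hankel function, extends holomorphically to $z=\Psi_{\omega'}(y)-y'$. There it and its gradient are $O(\lambda^Ce^{-\lambda\Im\sqrt{z\cdot z}})$, and $\lambda\Im\sqrt{z\cdot z}\ge\tau\sigma\theta/4\ge\tau M$. This proves \eqref{hol}.

\medskip
We can now apply Lemma \ref{prob}. With $X=\|F\|_{L^p}$, the bounds \eqref{Gamma}, \eqref{F0} and \eqref{S} give
$$X\lessapprox(\theta/\eta)^{1/2}(1+X)^{1/2}+(\varepsilon\sigma/\eta^2)^{1/3}(1+X)^{2/3}+h .$$
By \eqref{par}, this implies $X\le\eta(1+X)$ for large $\lambda$, and so $X\le2\eta$. The probability that $|F|>1$ is therefore at most $(2\eta)^p$. Since $p$ is an arbitrary even integer, Proposition \ref{p3} and Theorem \ref{t4} follow. \qed

\end{document}
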